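\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rbar}{\overline{\mathbb{R}}}
\newcommand{\Rtilde}{\widetilde{\mathbb{R}}}
\newcommand{\Ran}{\mathbb{R}_{\mathrm{an}}}
\newcommand{\Rab}{\mathbb{R}_{\mathrm{ab}}}
\newcommand{\Rres}{\mathbb{R}_{\mathrm{e}}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
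\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Talg}{T_{\mathrm{alg}}}
\DeclareMathOperator{\dcl}{dcl}

\begin{document}
\title[Powers are hard to avoid]{Powers are hard to avoid:\\ the reducts of the real exponential field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the structures that lie, in the sense of definability, between the real field and the real exponential field $\R_{\exp}$. Each is generated by functions chosen among the powers and the exponential, restricted or not. In particular, a set definable in $\R_{\exp}$ is either semialgebraic or defines a restricted irrational power. More generally, we classify the structures between the real field and the expansion of $\R_{\exp}$ by the restricted exponential maps of all commutative algebraic groups. We also answer a question of Jones and Le Gal: maximal reducts with a given field of exponents need not be unique, although they are unique in $\Ran^{\R}$.
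\end{abstract}

\maketitle

\section{Introduction}

Given a set definable in the real exponential field $\R_{\exp}$, what can be defined from it using the field operations? We answer this question by listing all the possibilities, and we do the same when restricted trigonometric, elliptic and abelian functions are allowed. The basic theory of o-minimality, as in \cite{vdd:tame}, is used freely.

Throughout, a \emph{structure} is an expansion of the real ordered field $\Rbar$, definability is with parameters, and two structures with the same definable sets are identified. We call $\cS$ a \emph{reduct} of $\cR$, and write $\cS\subseteq\cR$, if $\cR$ defines every set that $\cS$ defines. So our reducts always contain the field. By Miller's dichotomy \cite{mil:exp}, an o-minimal structure $\cS$ either defines $\exp$ or is polynomially bounded. In the second case, the $\alpha$ such that $x^\alpha$ is definable on $(0,\infty)$ form the \emph{field of exponents} $k(\cS)$, and every nonzero definable germ at $+\infty$ is asymptotic to some $cx^\alpha$ with $c\ne0$ and $\alpha\in k(\cS)$. In the first case we put $k(\cS)=\infty$. For a subfield $K$ of $\R$, we write $\cS^K$ for the expansion of $\cS$ by the powers with exponents in $K$, and we put $\cS^\infty=(\cS,\exp)$. The \emph{restricted} powers and exponential are the functions $x^\alpha|_{[1,2]}$ and $\exp|_{[0,1]}$.

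We first recall some earlier work. Below the real field, the analogous classification problem was studied by Marker, Peterzil and Pillay \cite{mpp} and by Peterzil \cite{pet}; see also \cite{asp}. Above the field, there are two kinds of results. Those of the first kind say that one given function is not definable from others. Bianconi proved that no restriction of the sine is definable in $\R_{\exp}$ \cite{bia:sin}, and that a restriction of $x^\beta$ is definable from $x^{\alpha_1},\dots,x^{\alpha_n}$ only if $\beta\in\Q(\alpha_1,\dots,\alpha_n)$ \cite{bia:power}. Jones, Kirby and Servi \cite{jks} decided when Weierstrass functions are locally definable from one another. Such results separate known structures, but do not say what lies between them.

Results of the second kind stem from the conjecture of van den Dries and Miller \cite{vdd:mil:geocat} that $\Ran^\R$ is maximal among the polynomially bounded reducts of $\R_{\mathrm{an},\exp}$. Soufflet \cite{sou} and Kuhlmann and Kuhlmann \cite{kuh} treated functions of one variable. Jones and Le Gal \cite{jl} proved the following analogue: if $\Rtilde$ is o-minimal and defines all restricted powers, if $\Rtilde\subseteq\cS\subseteq\Rtilde^\R$, and if $k(\cS)=k(\Rtilde)$, then $\cS=\Rtilde$. In all this work the restricted functions are part of the base structure, and only their behaviour at infinity is in question. Here the base is the bare field, and the restricted functions have to be found as well.

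For a subfield $F$ of $\R$, let $\R_F$ be the expansion of $\Rbar$ by the restricted powers with exponents in $F$. Let $\Rres$ be the expansion of $\Rbar$ by the restricted exponential.

\begin{thm}\label{main}
The reducts of $\R_{\exp}$ are exactly
\begin{enumerate}[\rm(i)]
\item the structures $\R_F^K$, for subfields $K\subseteq F\subseteq\R$;
\item the structures $\Rres^K$, for subfields $K\subseteq\R$;
\item the structure $\R_{\exp}$.
\end{enumerate}
The structures in this list are pairwise distinct.
\end{thm}

Thus a set definable in $\R_{\exp}$, in any number of variables, is interdefinable with a collection of very simple functions of one variable. The following statements can be read off the list. The first explains our title.

\begin{cor}\label{cor:list}
\begin{enumerate}[\rm(1)]
\item If $X$ is definable in $\R_{\exp}$ and is not semialgebraic, then $(\Rbar,X)$ defines a restricted power with irrational exponent.
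\item Every proper reduct of $\R_{\exp}$ is a reduct of $\Rres^\R$.
\item The lattice of reducts of $\R_F$ is the lattice of subfields of $F$. In particular, no structure lies strictly between $\Rbar$ and $(\Rbar,x^{\sqrt2}|_{[1,2]})$.
\end{enumerate}
\end{cor}

The next example shows where the powers come from, and why two fields are needed.

\begin{ex}
Let $\alpha,\beta$ be algebraically independent, and put $F=\Q(\alpha,\beta)$ and $h(x)=x^\alpha(1+x)^\beta$. Differentiating $h$ does not separate the two factors, since $h'/h$ is rational. However,
\[
h(x)h(y)=u^\alpha w^\beta\qquad\text{with } u=xy,\quad w=(1+x)(1+y),
\]
and $u,w$ are local coordinates off the diagonal. So any restriction of $h$ to an interval defines both restricted powers. The restrictions of $h$ to $(1,2)$, $(0,1)$ and $(1,\infty)$ therefore generate $\R_F^{\Q}$, $\R_F^{\Q(\alpha)}$ and $\R_F^{\Q(\alpha+\beta)}$ respectively. Geometrically, we have multiplied the curve $(x,1+x,h(x))$ by itself, and obtained an open piece of a Lie subgroup of $\R_{>0}^3$.
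\end{ex}

Our general result says that pieces of Lie subgroups account for all reducts in a much larger structure. We need some terminology to state it. By a \emph{group} we mean the identity component $G$ of the real points of a given connected commutative algebraic group over $\R$. We view $G$ as a semialgebraic analytic submanifold of some $\R^N$, and usually write it additively. Homomorphisms are those induced by algebraic ones. We write $\Ga=(\R,+)$ and $\Gm=(\R_{>0},\cdot)$. Let $\exp_G:\fg\to G$ be the exponential map, and let $\Rab$ be the expansion of $\R_{\exp}$ by the restrictions of all the maps $\exp_G$ to compact boxes. It is a reduct of $\R_{\mathrm{an},\exp}$, and so is o-minimal \cite{vdd:mil:Ranexp}. It defines the restricted sine and, by restriction of scalars, the restrictions to compact boxes of all elliptic and abelian functions.

A \emph{subspace} is a real linear subspace $\fh\subseteq\fg$, given together with its ambient group $G$. It is \emph{algebraic} if it is the Lie algebra of an algebraic subgroup. We identify all tangent spaces of $G$ with $\fg$ by translation. A \emph{plaque} of $\fh$ is a nonempty $C^1$ submanifold of $G$ whose tangent space at every point is $\fh$. A structure $\cS$ \emph{locally defines} $\fh$ if it defines a plaque of $\fh$, and $\cH(\cS)$ denotes the family of subspaces that $\cS$ locally defines. For instance, consider the lines
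\[
\fp_\alpha=\R\cdot(1,\alpha)\subseteq\operatorname{Lie}(\Gm\times\Gm),\qquad
\fe=\R\cdot(1,1)\subseteq\operatorname{Lie}(\Ga\times\Gm).
\]
To define them locally is to define the restricted $x^\alpha$ and the restricted exponential, respectively.

For a family $\cH$ of subspaces, let $\R_\cH$ be the smallest structure that locally defines all its members (generators are given in Section \ref{simple}). We say that $\cH$ is \emph{closed} if it contains the algebraic subspaces and is stable under finite products, intersections, and images by homomorphisms. A subfield $K$ of $\R$ is \emph{admissible} for $\cH$ if $\fp_\alpha\in\cH$ for all $\alpha\in K\setminus\Q$, and $K=\infty$ is admissible if $\fe\in\cH$.

\begin{thm}\label{general}
The map $(\cH,K)\mapsto\R_\cH^K$ is a bijection from the pairs consisting of a closed family $\cH$ and an admissible $K$ onto the reducts of $\Rab$. Its inverse is $\cS\mapsto(\cH(\cS),k(\cS))$.
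\end{thm}

So the reducts of $\Rab$ are classified by linear data. Having a full list turns statements about particular functions into statements about all definable sets, as in the next corollary. Its first part extends to all arities a result of \cite{jl} on functions of one variable, which was the motivation for that paper. Its second part strengthens Bianconi's theorem on the sine.

\begin{cor}\label{cor:both}
Let $X\subseteq\R^n$ be definable in $\R_{\exp}$.
\begin{enumerate}[\rm(1)]
\item If $X$ is definable in $\Ran$, then it is definable in $\Rres$.
\item If $X$ is definable in the expansion of $\Rbar$ by the restricted sine and all restricted elliptic and abelian functions, then it is semialgebraic.
\end{enumerate}
\end{cor}

Corollary \ref{cor:list}(2) contrasts with a theorem of Randriambololona \cite{ran}, who found infinitely many maximal polynomially bounded reducts of $\R_{\mathrm{an},\exp}$. Jones and Le Gal ask whether such behaviour can occur in the polynomially bounded setting. By their theorem, a polynomially bounded $\Rtilde$ that defines all restricted powers is maximal among the reducts of $\Rtilde^\R$ with field of exponents $k(\Rtilde)$. Is it the only maximal one? They suspected that it might not be. We confirm this, and show that the answer is nevertheless positive for $\Ran$. Say that an o-minimal structure \emph{has asymptotic expansions} if, for every definable germ $h$ at $0^+$ and every $N$, there is a finite sum $p=\sum a_ix^{s_i}$, with real $a_i$ and $s_i$, such that $h-p=O(x^N)$.

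\begin{thm}\label{question}
\begin{enumerate}[\rm(1)]
\item There is a polynomially bounded o-minimal structure $\Rtilde\supseteq\Ran$, with $k(\Rtilde)=\Q$, such that at least continuum many reducts of $\Rtilde^\R$ are maximal among those with field of exponents $\Q$.
\item Let $\cR$ be an o-minimal structure that defines all real powers and has asymptotic expansions, and let $K$ be a subfield of $\R$. Then there is a greatest reduct $\cS$ of $\cR$ with $k(\cS)\subseteq K$. For $\cR=\Ran^\R$ it is $\Ran^K$.
\end{enumerate}
\end{thm}

The paper is arranged as follows. In Section \ref{setting} we attach to each reduct, and each point of a saturated model, a tangent space. Two nested reducts are equal if these spaces agree, and we prove Theorems \ref{main} and \ref{general} by comparing them, using four lemmas established afterwards. The first, in Section \ref{ax}, is a version of Ax's theorem \cite{ax} in which an arbitrary reduct takes the place of algebraic geometry. It produces the plaques. The second, in Section \ref{simple}, translates known model completeness theorems into a statement about tangent spaces. The third, in Section \ref{infinity}, controls a definable subset of a Lie subgroup at infinity, and is where the field of exponents enters. The fourth, in Section \ref{nothing}, computes $\cH(\R_\cH^K)$. The combination of model completeness with Ax's theorem goes back to Bianconi, and is also the basis of \cite{jks}. Finally, Theorem \ref{question} is proved in Section \ref{maximal}, by constructing automorphisms of a Hahn field.

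\section{Loci, and the proof of the classification}\label{setting}

If $P$ is a plaque of $\fh$ and $p\in P$, then $P-p$ coincides near $0$ with $\exp_G(B)$, for a small open neighbourhood $B$ of $0$ in $\fh$. So a structure $\cS$ locally defines $\fh$ if and only if it defines $\exp_G(B)$ for arbitrarily small such $B$. It follows that $\cH(\cS)$ is closed, and that every $\R_\cH^K$ is a reduct of $\Rab$. Conversely, the graph of $\exp_G$ is a plaque in the group $\fg\times G$, and $\exp_G$ is definable on any compact box as soon as it is definable near $0$. Hence $\Rab=\R_\cH^\infty$ when $\cH$ is the family of all subspaces.

Fix a $(2^{\aleph_0})^+$-saturated elementary extension $M$ of $\Rab$. Let $\cS\subseteq\Rab$. Sets definable in $\cS$ have real parameters, and we say that such a set contains a tuple $y$ from $M$ if its interpretation in $M$ does. Types and the definable closure $\dcl_\cS$ are taken over $\R$. Let $\dim_\cS y$ be the least dimension of an $\cS$-definable set containing $y$. This is also the rank of $y$ for the pregeometry $\dcl_\cS$.

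Let $G$ be a group and $y\in G(M)$. An \emph{$\cS$-locus} of $y$ is a connected $\cS$-definable $C^1$ submanifold $W$ of $G$ that contains $y$ and has dimension $\dim_\cS y$. By cell decomposition, every $\cS$-definable set containing $y$ contains an $\cS$-locus. A locus contained in another is open in it. So the $M$-vector space
\[
T_\cS(y):=T_yW\subseteq\fg\otimes M
\]
does not depend on $W$. Its dimension is $\dim_\cS y$. We write $\Talg(y)$ when $\cS=\Rbar$, and we use the same letter for a subspace $\fh$ and for $\fh\otimes M$. We shall use the following properties.
\begin{enumerate}[(T1)]
\item If $Z$ is an $\cS$-definable $C^1$ submanifold containing $y$, then $T_\cS(y)\subseteq T_yZ$. In particular, $\cS_0\subseteq\cS$ implies $T_\cS(y)\subseteq T_{\cS_0}(y)$.
\item A semialgebraic condition on linear spaces that holds for $T_\cS(y)$ holds for all the tangent spaces of some $\cS$-locus of $y$.
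\item If $\pi$ is a homomorphism, then $d\pi(T_\cS(y))=T_\cS(\pi(y))$.
\end{enumerate}
The first two follow by shrinking a locus. For the third, take a locus $X$ of $\pi(y)$ and a locus $W\subseteq\pi^{-1}(X)$ of $y$. The critical values of $\pi:W\to X$ form a definable set of dimension less than $\dim X$, so $\pi(y)$ is a regular value.

Finally, let $\fl_\cS(y)$ be the smallest real subspace of $\fg$ that contains $T_\cS(y)$.

The main step in the classification is the following.

\begin{claim}\label{claim}
Let $\cH$ be any family of subspaces, let $K$ be admissible for $\cH$, and let $\cS_0\subseteq\cS\subseteq\R_\cH^K$ with $k(\cS_0)=k(\cS)$. Suppose that, whenever $G$ is a finite product of copies of $\Ga$ and of ambient groups of members of $\cH$, the structures $\cS_0$ and $\cS$ locally define the same subspaces of $\fg$. Then $\cS_0=\cS$.
\end{claim}

\begin{proof}
Put $\cR=\R_\cH^K$ and let $a\in M^n=\Ga^n(M)$. By Lemma \ref{lem:point}, the tuple $a$ extends to a point $y$ of a group $G$ as in the statement, such that
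\[
T_\cR(y)=\Talg(y)\cap\fh
\]
for some subspace $\fh$. By (T1),
\[
T_\cR(y)\subseteq T_\cS(y)\subseteq T_{\cS_0}(y)\subseteq\Talg(y).
\]
Let $\fl=\fl_\cS(y)$. By Lemma \ref{lem:ax}, we have $\fl\subseteq T_\cS(y)+\fh$, and $\cS$ locally defines $\fl$. Then $\cS_0$ locally defines $\fl$ as well, and Lemma \ref{lem:infinity} gives $T_{\cS_0}(y)\subseteq\fl$. So any $u\in T_{\cS_0}(y)$ can be written $u=u'+u''$ with $u'\in T_\cS(y)$ and $u''\in\fh$. Now
\[
u''=u-u'\in\Talg(y)\cap\fh=T_\cR(y)\subseteq T_\cS(y).
\]
Hence $T_{\cS_0}(y)=T_\cS(y)$, and $\dim_{\cS_0}y=\dim_\cS y$. The rank of $y$ is the sum of the rank of $a$ and the rank of $y$ over $a$, and neither summand increases on passing from $\cS_0$ to $\cS$. Therefore $\dim_{\cS_0}a=\dim_\cS a$. As $a$ was arbitrary, $\dcl_{\cS_0}=\dcl_\cS$ on $M$.

We conclude by a standard argument (compare \cite[Lemma 4.7]{vdd:dense}, used for the same purpose in \cite{jl}). We show by induction on their length that tuples with the same $\cS_0$-type have the same $\cS$-type. Suppose that $(a,b)$ and $(a',b')$ have the same $\cS_0$-type, with $b,b'\in M$. By induction and saturation, there is $b''$ such that $(a,b'')$ and $(a',b')$ have the same $\cS$-type. Then $b$ and $b''$ have the same order type over $\dcl_{\cS_0}(a)=\dcl_\cS(a)$, so by o-minimality they have the same $\cS$-type over $a$. This completes the induction. By compactness, every $\cS$-definable set is $\cS_0$-definable.
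\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\cS\subseteq\Rab$. The family $\cH(\cS)$ is closed and $k(\cS)$ is admissible for it. The structure $\cS_0=\R_{\cH(\cS)}^{k(\cS)}$ is a reduct of $\cS$ with $\cH(\cS_0)=\cH(\cS)$ and $k(\cS_0)=k(\cS)$. So $\cS_0=\cS$, by the Claim applied to the family of all subspaces.

Conversely, let $\cH$ be closed and $K$ admissible. Lemma \ref{lem:which} shows that $\cH(\R_\cH^K)=\cH$. If $K$ is a field then $\R_\cH^K\subseteq\Ran^K$, which is polynomially bounded with field of exponents $K$ by Miller \cite{mil:power}. So $k(\R_\cH^K)=K$, and this also holds for $K=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cS$ be a proper reduct of $\R_{\exp}$, so that $K=k(\cS)$ is a field. The exponents of the restricted powers definable in $\cS$ form a field $F\supseteq K$. Put $\cS_0=\Rres^K$ if $\cS$ defines the restricted exponential, and $\cS_0=\R_F^K$ otherwise. Then $\cS_0\subseteq\cS$ and $k(\cS_0)=K$. We apply the Claim to $\R_{\exp}=\R_{\{\fe\}}^\infty$.

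So let $G=G_1\times\dots\times G_n$, with each $G_i$ equal to $\Ga$ or $\Gm$, and let $\fh\subseteq\fg=\R^n$ belong to $\cH(\cS)$. After permuting the factors, $\fh$ is given by equations
\[
u_i=\sum_{j\le d}\alpha_{ij}u_j\qquad(d<i\le n).
\]
Fix $j\le d<i$. Intersecting $\fh$ with the algebraic subspace on which all of $u_1,\dots,u_d$ except $u_j$ vanish, and projecting to $G_j\times G_i$, we see that the line $\R\cdot(1,\alpha_{ij})$ is in $\cH(\cS)$. So $\cS$ defines, near the identity, the morphism of Lie groups $\phi_{ij}:G_j\to G_i$ with derivative $\alpha=\alpha_{ij}$. This map is one of $\alpha x$, $e^{\alpha x}$, $\alpha\log x$ and $x^\alpha$, so it is definable near the identity in $\cS_0$. The equations $x_i=\sum_{j\le d}\phi_{ij}(x_j)$, with the sum taken in $G_i$, then give an $\cS_0$-definable plaque of $\fh$. By the Claim, $\cS=\cS_0$.

It remains to separate the structures in the list. As above, $k(\R_F^K)=k(\Rres^K)=K$. By Corollary \ref{cor:bianconi}, the structure $\R_F^K$ determines $F$ and does not define the restricted exponential.
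\end{proof}

The first part of this proof works with any one-dimensional groups $G_i$, the $\phi_{ij}$ being local morphisms. For example, every reduct of $(\R_{\exp},\sin|_{[0,1]})$ is generated by functions of one variable. Besides those in Theorem \ref{main}, one only needs restrictions of $\sin x$, $\sin(\alpha\arcsin x)$ and $\sin(\alpha\log x)$.

\section{Ax's theorem for an arbitrary reduct}\label{ax}

In this section we find plaques in a reduct about which nothing is assumed. For $\cS=\Rbar$, the second part of the lemma is essentially Ax's theorem on analytic subgroups of algebraic groups \cite{ax}. The first part is the familiar argument by which an irreducible set generates a group in finitely many steps.

\begin{lemma}\label{lem:ax}
Let $\cS\subseteq\cR\subseteq\Rab$, let $y\in G(M)$, and put $\fl=\fl_\cS(y)$.
\begin{enumerate}[\rm(1)]
\item The structure $\cS$ locally defines $\fl$.
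\item If $\fh$ is a subspace with $T_\cR(y)\subseteq\fh$, then $\fl\subseteq T_\cS(y)+\fh$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue with real points, and write $\log$ for the local inverse of $\exp_G$ at $0$.

(1) By (T2), choose an $\cS$-locus $W$ of $y$ whose tangent spaces all lie in $\fl$. The sum of the spaces $T_wW$, for real $w\in W$, is a real subspace which contains $T_yW$ by transfer. So this sum is $\fl$, and there are real points $w_1,\dots,w_m\in W$ with $T_{w_1}W+\dots+T_{w_m}W=\fl$. Let $W_i$ be a small connected definable open neighbourhood of $w_i$ in $W$. The map
\[
W_1\times\dots\times W_m\to\fg,\qquad (x_1,\dots,x_m)\mapsto\sum_i\log(x_i-w_i)
\]
takes its values in $\fl$, and is a submersion to $\fl$ if the $W_i$ are small enough. Its image is then a small open neighbourhood $B$ of $0$ in $\fl$. So $\exp_G(B)=\sum_i(W_i-w_i)$ is an $\cS$-definable plaque of $\fl$.

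(2) By (T2), choose an $\cS$-locus $W$ of $y$ on which $\dim(T_wW\cap\fh)$ is constant, and an $\cR$-locus $Y\subseteq W$ of $y$ whose tangent spaces all lie in $\fh$. Fix a real point $w_0\in Y$, and for $w\in W$ near $w_0$ put
\[
\phi(w)=\log(w-w_0)+\fh\in\fg/\fh.
\]
The differential of $\phi$ at $w$ is the quotient map $T_wW\to\fg/\fh$, so $\phi$ has constant rank. By the rank theorem, $\phi$ maps a neighbourhood of $w_0$ in $W$ submersively onto a submanifold $Z$ of $\fg/\fh$. On this neighbourhood,
\[
(T_wW+\fh)/\fh=T_{\phi(w)}Z.
\]
But $\phi$ is constant on $Y$ near $w_0$. So $T_wW+\fh$ is locally constant on $Y$. As $Y$ is connected, it is equal to a fixed real subspace $\fk$ for all $w\in Y$. By transfer, $T_\cS(y)+\fh=\fk$, and $\fl\subseteq\fk$ by the minimality of $\fl$.
\end{proof}

\section{Definable sets come from plaques}\label{simple}

In this section $\cH$ is any family of subspaces, $K$ is admissible for $\cH$, and $\cR=\R_\cH^K$. Our aim is Lemma \ref{lem:point}. It rests on Lemma \ref{lem:exist}, which for $\cR=\R_{\exp}$ is just Wilkie's theorem \cite{wil}. In general we use the following results.

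\begin{thm}[Gabrielov \cite{gab}]\label{th:gab}
Let $\mathcal F$ be a family of functions, each analytic near some cube $[-1,1]^d$, that is closed under partial derivatives. In the expansion of $\Rbar$ by their restrictions to these cubes, every definable set is existentially definable.
\end{thm}

\begin{thm}[van den Dries and Speissegger, Miller]\label{th:qe}
Let $\cS\subseteq\Ran$, in the language with the order and a symbol for each definable function.
\begin{enumerate}[\rm(1)]
\item If $\cS$ defines the restricted exponential, then $(\cS,\exp,\log)$ has quantifier elimination.
\item If $\cS$ defines the restricted powers with exponents in a field $F$, then $(\cS,(x^\alpha)_{\alpha\in F})$ has quantifier elimination.
\end{enumerate}
\end{thm}

Part (1) is a case of \cite[Theorem B]{vdd:spe:multi}. For part (2), see \cite{mil:power,mil:upgrade}. Since \cite{mil:power} is written for particular structures, we recall the argument, isolating a step that is needed again in Section \ref{maximal}.

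Let $v$ be the natural valuation on an ordered field extending $\R$. Its \emph{units} are the $u$ with $1/n<|u|<n$ for some integer $n>0$. Suppose that $A\preceq N$ are elementary extensions of a polynomially bounded o-minimal structure $\cS$. Their value groups are vector spaces over $k(\cS)$. The Wilkie inequality \cite[Section 5]{vdd:Tconvex} implies that, for $b_1,\dots,b_n\in N$, the quotient $v(\dcl(A,b_1,\dots,b_n)^\times)/v(A^\times)$ has dimension at most $n$.

\begin{lemma}\label{lem:monomial}
With $\cS$, $A$ and $N$ as above, let $D$ be a subgroup of $N^{>0}$ that contains $A^{>0}$ and is stable under the powers with exponents in $k(\cS)$. Suppose that all the units in $D$ lie in $A$. Let $\sigma$ be an embedding of ordered groups from $D$ into the positive part of another elementary extension of $\cS$. Suppose that $\sigma$ commutes with these powers and is elementary on $A^{>0}$. Then $\sigma$ is elementary, and $v(\dcl(D)^\times)=v(D)$.
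\end{lemma}

\begin{proof}
Put $k=k(\cS)$. It is enough to treat, by induction on $n$, the subgroups $D_n=A^{>0}b_1^k\cdots b_n^k$, where the $b_i$ are $k$-linearly independent in $D/A^{>0}$. By the assumption on units, the $v(b_i)$ are independent over $v(A^\times)$. So $v(\dcl(D_n)^\times)=v(D_n)$ by the Wilkie inequality. In particular, each positive element of $\dcl(D_{n-1})$ lies in an interval $[d/m,md]$, with $d\in D_{n-1}$ and $m$ a positive integer. The endpoints of this interval are in $D_{n-1}$, and $b_n$ lies outside it. Hence $\sigma(b_n)$ realizes the image of the cut of $b_n$ over $\dcl(D_{n-1})$, and $\sigma$ is elementary on $D_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:qe}(2)]
Let $N,N'$ be models, with $N'$ being $|N|^+$-saturated, and let $\sigma:A\to N'$ be an embedding of a proper substructure of $N$. It suffices to extend $\sigma$ to a larger substructure. By the choice of language, $A$ is $\dcl_\cS$-closed and $\sigma$ is $\cS$-elementary.

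If $v(A^\times)=v(N^\times)$, put $D=A^{>0}$ and $B=N$, and extend $\sigma$ to an $\cS$-elementary map on $B$. Otherwise, take $b>0$ with $v(b)\notin v(A^\times)$, and $b'\in N'$ realizing the image of its cut over $A$. Put $D=A^{>0}b^F$ and $B=\dcl_\cS(D)$. Since $A$ is stable under the powers with exponents in $F$, the units of $D$ lie in $A$, and the map $ab^\alpha\mapsto\sigma(a)b'^\alpha$ is increasing (compare $b$ with $a^{-1/\alpha}$). By Lemma \ref{lem:monomial}, it extends to an $\cS$-elementary map on $B$, and $v(B^\times)=v(D)$.

In both cases, every positive element of $B$ is a product $du$, with $d\in D$ and $u$ a unit. For $\alpha\in F$, the element $u^\alpha$ is the value at $u$ of an $\cS$-definable function. So $B$ is stable under $x^\alpha$, and the extension of $\sigma$ commutes with it.
\end{proof}

\begin{lemma}\label{lem:exist}
Every set definable in $\cR$ has the form
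\begin{equation}\label{eq:exist}
\{x:\ (x,p)\in V\text{ for some }p\in P_1\times\dots\times P_m\},
\end{equation}
where $V$ is semialgebraic and the $P_i$ are $\cR$-definable plaques of members of $\cH$.
\end{lemma}

\begin{proof}
The sets of the form \eqref{eq:exist} include the semialgebraic sets, and are stable under finite unions, intersections and products, and under semialgebraic images. So if the graphs of some functions have this form, then so does every set existentially definable from them over $\Rbar$.

We first give generators for $\R_\cH$. Let $\fh\in\cH$ have dimension $d>0$ and ambient group $G\subseteq\R^N$. After an affine change of coordinates, some plaque of $\fh$ is the graph of an analytic map $\phi:(-3,3)^d\to\R^{N-d}$. Near each of its points, this graph agrees with a translate of any given plaque of $\fh$. By compactness, every structure that locally defines $\fh$ therefore defines the graph $P$ of $\phi$ over $(-2,2)^d$. So $\R_\cH$ exists, and is generated by the restrictions to $[-1,1]^d$ of the components of these maps $\phi$ and of all their partial derivatives.

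Let $U\supseteq P$ be the open semialgebraic subset of $G$ where the differential of the projection $G\to\R^d$ is bijective on $\fh$. On $U$ there are unique vector fields $\xi_1,\dots,\xi_d$ with values in $\fh$ that lift the coordinate fields of $\R^d$. They are semialgebraic, analytic and tangent to $P$. Each partial derivative of $\phi$ at $x$ is obtained by applying some of the $\xi_i$ to the last $N-d$ coordinates, and evaluating at $(x,\phi(x))$. So it is a semialgebraic function of this point of $P$, and the graphs of our generators have the form \eqref{eq:exist}. By Theorem \ref{th:gab}, so do all sets definable in $\R_\cH$.

Finally, the graphs of $x^\alpha$ and $\exp$ are plaques of $\fp_\alpha$ and $\fe$. Since $K$ is admissible, the lemma follows from Theorem \ref{th:qe}, applied to $\cS=\R_\cH$.
\end{proof}

\begin{lemma}\label{lem:point}
Let $G$ be a group and $a\in G(M)$. There are $\fh_1,\dots,\fh_m\in\cH$, with ambient groups $G_1,\dots,G_m$, and a point $y\in(G\times G_1\times\dots\times G_m)(M)$ projecting to $a$, such that
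\[
T_\cR(y)=\Talg(y)\cap\fh,\qquad\text{where }\fh=\fg\times\fh_1\times\dots\times\fh_m.
\]
\end{lemma}

\begin{proof}
Let $X$ be an $\cR$-locus of $a$. By Lemma \ref{lem:exist}, we have $X=\pi(V_0\cap P)$, where $\pi$ is the projection to $G$, the set $V_0$ is semialgebraic, and $P=G\times P_1\times\dots\times P_m$ is an $\cR$-definable plaque of a subspace $\fh$ as in the statement. Choose $y_0\in(V_0\cap P)(M)$ above $a$, and an $\Rbar$-locus $V\subseteq V_0$ of $y_0$ on which $\dim(T_wV\cap\fh)$ is constant.

Near a real point $w_0$ of $Y=V\cap P$, the plaque $P$ is the zero set of the map $w\mapsto\log(w-w_0)+\fh$, whose restriction to $V$ has constant rank. So $Y$ is a $C^1$ manifold, with $T_wY=T_wV\cap\fh$ at every point. As in the proof of (T3), the point $a$ is a regular value of $\pi:Y\to X$. Its fibre contains $y_0$, and so has dimension $\dim Y-\dim X$. By saturation, this fibre contains a point $y$ of rank $\dim Y-\dim X$ over $a$. Then $\dim_\cR y=\dim Y$, and by (T1)
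\[
T_\cR(y)=T_yY=T_yV\cap\fh\supseteq\Talg(y)\cap\fh\supseteq T_\cR(y).\qedhere
\]
\end{proof}

\section{Subgroups at infinity}\label{infinity}

A plaque and its translates only give access to the bounded parts of a Lie subgroup. We now show that a definable subset of the subgroup can go to infinity only in directions allowed by the field of exponents.

\begin{lemma}\label{lem:infinity}
Let $\cS_0\subseteq\cS\subseteq\Rab$ with $k(\cS_0)=k(\cS)$, and let $y\in G(M)$. If $\cS_0$ locally defines $\fl=\fl_\cS(y)$, then $T_{\cS_0}(y)\subseteq\fl$.
\end{lemma}

\begin{proof}
Put $L=\exp_G(\fl)$, and let $\Omega$ be the kernel of $\exp_G$, which is countable. Let $W$ be an $\cS$-locus of $y$ whose tangent spaces lie in $\fl$. After translating by a real point we may assume that $0\in W$. Then $W\subseteq L$, since $W$ is connected.

It suffices to find an $\cS_0$-definable set $Z$ with $W\subseteq Z\subseteq L$. Indeed, a $C^1$ path in $G$ that lies in $L$ lifts to a path in $\fl+\Omega$. Its image in $\fg/\fl$ is countable, hence a point. So any $\cS_0$-locus of $y$ contained in $Z$ has its tangent spaces in $\fl$. From now on we work over $\R$, and use two remarks.
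\begin{enumerate}[(a)]
\item If $B\subseteq\fl$ is bounded, then $\exp_G(B)$ is contained in an $\cS_0$-definable subset of $L$, namely a finite union of translates of a small plaque.
\item If $U_1,U_2$ are linear subspaces of $\fg$, then a subset of $U_1$ at bounded distance from $U_2$ is contained in $B+(U_1\cap U_2)$ for some bounded $B\subseteq U_1$.
\end{enumerate}

We first reduce to a linear group. By Chevalley's theorem, the algebraic group underlying $G$ is an extension of an abelian variety by the product of a vector group and a torus. The quotient of a real torus by its maximal split subtorus has a compact group of real points. So $G$ has a closed subgroup $A$, algebraically identified with $\Ga^p\times\Gm^q$, such that $G/A$ is compact. Let $\fa=\R^p\times\R^q$ be its Lie algebra, and put $\fm=\fl\cap\fa$.

Choose a compact box $C\subseteq\fg$ with $\exp_G(\fa+C)=G$. The restriction of $\exp_G$ to $\fa+C$ is definable in $\Rab$, and hence so is
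\[
W^*=\{u\in\fa+C:\ \exp_G(u)\in W\}\subseteq\fl+\Omega.
\]
The image of $W^*$ in $\fg/\fl$ is countable and definable, and therefore finite. Thus $W^*\subseteq\fl+\Omega_0$ for a finite $\Omega_0\subseteq\Omega$, and $W\subseteq\exp_G(\fl\cap(\fa+C-\Omega_0))$. By (b) and (a), there is an $\cS_0$-definable $Q\subseteq L$ with
\[
W\subseteq Q+\exp_G(\fm).
\]
If $k(\cS)=\infty$, then $\cS_0$ defines $\exp_G(\fm)$, and we take $Z=Q+\exp_G(\fm)$.

So suppose that $\cS$ is polynomially bounded, with field of exponents $k$. Put
\[
W'=(W-Q)\cap\exp_G(\fm),
\]
so that $W\subseteq Q+W'$. The set $(W-Q)\cap A$ is $\cS$-definable and is contained in $L\cap A$, which is a countable union of cosets of $\exp_G(\fm)$. Each of its connected components lies in a single coset. So $W'$ is a union of some of these components, and is $\cS$-definable.

Write the points of $A$ as $(z,x)\in\R^p\times\R_{>0}^q$, so that $(z,\log x)\in\fm$ on $W'$. Let $E\subseteq\R^q$ be the real span of
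\[
\{\lambda\in k^q:\ (0,\lambda)\in\fm\}.
\]
Then $E$ is the common kernel of finitely many linear forms $\ell$ with coefficients $\ell_i\in k$. The corresponding monomials $x^\ell=\prod x_i^{\ell_i}$ are definable in $\cS_0$.

We claim that each $\ell(\log x)$ is bounded on $W'$. If not, after possibly changing the sign of $\ell$, definable choice gives an $\cS$-definable curve $(z(s),x(s))$ in $W'$ with $x(s)^\ell>s$ for all large $s$. There is $\lambda\in k^q$ with $\log x(s)=\lambda\log s+O(1)$, and $\ell(\lambda)\ge1$. Let $(\mu,\nu)$ be any linear form on $\R^p\times\R^q$ that vanishes on $\fm$. Then
\[
\mu(z(s))=-\nu(\lambda)\log s+O(1).
\]
The left side is definable in $\cS$, so it is ultimately zero or asymptotic to a multiple of a power of $s$. Hence $\nu(\lambda)=0$. This shows that $(0,\lambda)\in\fm$. But then $\lambda\in E$, contrary to $\ell(\lambda)\ge1$.

So $\{(z,\log x):(z,x)\in W'\}$ is a subset of $\fm$ at bounded distance from $\R^p\times E$. Since $\{0\}\times E\subseteq\fm$, we have $\fm\cap(\R^p\times E)=E_0\times E$ for some linear subspace $E_0\subseteq\R^p$. The subgroup $D=\exp_G(E_0\times E)$ of $L$ is defined in $A$ by the conditions $z\in E_0$ and $x^\ell=1$, so it is $\cS_0$-definable. By (b) and (a), we have $W'\subseteq Q'+D$ for an $\cS_0$-definable $Q'\subseteq L$. We take $Z=Q+Q'+D$.
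\end{proof}

\section{No other plaques are definable}\label{nothing}

In this section we prove the last lemma used in Section \ref{setting}, and deduce Corollary \ref{cor:both}.

\begin{lemma}\label{lem:which}
Let $K$ be admissible for a family $\cH$, and suppose that $\cR=\R_\cH^K$ locally defines $\fk\subseteq\fg$. Then there are $\fh_1,\dots,\fh_m\in\cH$, with ambient groups $G_1,\dots,G_m$, and an algebraic subspace $\fv\subseteq\fg\times\fg_1\times\dots\times\fg_m$, such that $\fk$ is the projection to $\fg$ of
\[
\fv\cap(\fg\times\fh_1\times\dots\times\fh_m).
\]
\end{lemma}

\begin{proof}
Choose $a\in G(M)$ in a definable plaque of $\fk$, with $\dim_\cR a=\dim\fk$. Then $T_\cR(a)=\fk$. Take $y$ and $\fh$ as in Lemma \ref{lem:point}, let $G'$ be the product group containing $y$, and let $\pi:\fg'\to\fg$ be the projection. By (T3), we have $\pi(T_\cR(y))=\fk$.

Put $\fv=\fl_{\Rbar}(y)$. By Lemma \ref{lem:ax}(1), the set $\exp_{G'}(B)$ is semialgebraic for some small open neighbourhood $B$ of $0$ in $\fv$. Its Zariski closure has dimension $\dim\fv$, and contains $\exp_{G'}(\fv)$ by analytic continuation. Being the Zariski closure of a subgroup, it is an algebraic subgroup, and its Lie algebra must be $\fv$. So $\fv$ is algebraic.

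Since $T_\cR(y)\subseteq\fv\cap\fh$, we have $\fk\subseteq\pi(\fv\cap\fh)$. For the converse, put $\fh'=\fh\cap\pi^{-1}(\fk)$. Then $T_\cR(y)\subseteq\fh'$, so Lemma \ref{lem:ax}(2) gives $\fv\subseteq\Talg(y)+\fh'$. As $\fh'\subseteq\fh$, it follows that
\[
\fv\cap\fh\subseteq(\Talg(y)\cap\fh)+\fh'=T_\cR(y)+\fh'=\fh'.
\]
Hence $\pi(\fv\cap\fh)\subseteq\fk$.
\end{proof}

As a first consequence we recover the result of \cite{bia:power} that we needed.

\begin{cor}[Bianconi]\label{cor:bianconi}
Let $K\subseteq F$ be subfields of $\R$. Then $\R_F^K$ defines the restricted $x^\beta$ only for $\beta\in F$, and does not define the restricted exponential.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:which} with $\cH=\{\fp_\alpha:\alpha\in F\}$ and $\fk=\fp_\beta$. The algebraic subspaces for a power of $\Gm$ are defined over $\Q$. So $\fp_\beta$ is defined over $F$, and $\beta\in F$. If the restricted exponential were definable, it would be definable in $\R_{F'}^{F'}$ for a finitely generated field $F'$. So would all restricted powers, contrary to the first assertion.
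\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:both}]
In case (1), the structure $(\Rbar,X)$ has field of exponents $\Q$, so it is a reduct of $\Rres$ by Theorem \ref{main}.

In case (2), $X$ is definable in $\R_\cH^\Q$, where $\cH$ consists of the Lie algebras of the graphs of $\exp_G$, for compact groups $G$. By Corollary \ref{cor:list}(1), it suffices to show that $\R_\cH^\Q$ locally defines $\fp_\beta$ only for rational $\beta$. Apply Lemma \ref{lem:which} to $\fk=\fp_\beta$. The group $G_1\times\dots\times G_m$ is the product of a vector group and a compact group, so none of its algebraic subgroups has a nontrivial split torus as a quotient. By Goursat's lemma, $\fv=\fv_1\times\fv_2$, with $\fv_1\subseteq\operatorname{Lie}(\Gm^2)$ algebraic. Then $\fp_\beta=\fv_1$, and $\beta\in\Q$.
\end{proof}

\section{Maximal reducts with given exponents}\label{maximal}

In this section we prove Theorem \ref{question}. Let $\HH=\R((t^\R))$ be the Hahn field, with $t$ positive and infinitesimal. Its natural valuation $v$ is real valued, with $v(t^r)=r$. We use Kaplansky's theorem \cite{kaplansky} that, in residue characteristic zero, the spherically complete immediate extension of a valued field is unique up to isomorphism over that field.

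Suppose that $\cR$ is a polynomially bounded o-minimal structure that defines all real powers. Its field $H$ of definable germs at $0^+$ is an elementary extension of $\cR$. Suppose that $H$ is embedded in $\HH$ as an ordered field over $\R$, with $x^r$ going to $t^r$. As $\cR$ is polynomially bounded, $H$ has a spherically complete immediate elementary extension (Kaplan \cite[Section 1]{kaplan}). By Kaplansky's theorem we may identify this extension with $\HH$. So $\HH$ becomes an elementary extension of $H$, and each reduct of $\cR$ has an interpretation in $\HH$.

An additive map $\chi:\R\to\R$ gives an automorphism of the ordered field $\HH$,
\[
\tau_\chi\Bigl(\sum a_rt^r\Bigr)=\sum a_re^{\chi(r)}t^r.
\]
We bound fields of exponents by means of the following observation.

\begin{lemma}\label{lem:test}
Let $\cS\subseteq\cR$, let $H\preceq N\preceq\HH$, and let $K$ be a subfield of $\R$. Suppose that for each $K$-linear $\chi$ there is an $\cS$-automorphism of $N$ over $\R$ that sends every $t^r$ to $\tau_\chi(t^r)$. Then $k(\cS)\subseteq K$.
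\end{lemma}

\begin{proof}
If $\alpha\in k(\cS)$, then $e^{\chi(\alpha)}t^\alpha=(e^{\chi(1)}t)^\alpha$, so $\chi(\alpha)=\alpha\chi(1)$. If $\alpha\notin K$, we can choose $\chi$ with $\chi(1)=0$ and $\chi(\alpha)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{question}(2)]
The hypothesis implies that $\cR$ is polynomially bounded. Taking asymptotic expansions embeds $H$ in the closure $N$ of the ring $\R[t^\R]$ in $\HH$.

We first check that $N\preceq\HH$. Let $A$ be maximal among the elementary substructures of $\HH$ with $H\subseteq A\subseteq N$, and suppose that $a\in N\setminus A$. A function of one variable definable over $A$ has its discontinuities in $A$, so it is continuous at $a$. As $A$ is dense in $N$, its value at $a$ is in $N$. So $\dcl_\cR(A,a)\subseteq N$, contrary to maximality. Hence $A=N$.

Let $\chi$ be $K$-linear. The map $\tau=\tau_\chi$ sends $\R[t^\R]$ onto itself, and so sends $N$ onto itself. Let $\cS\subseteq\cR$ with $k(\cS)\subseteq K$. Lemma \ref{lem:monomial}, applied to the group $\R_{>0}t^\R$ over $\R$, shows that $\tau$ is $\cS$-elementary on this group, and hence on $\R[t^\R]$. Let $B\supseteq\R[t^\R]$ be a maximal subset of $N$ on which $\tau$ is $\cS$-elementary. The elementary extension of $\tau|_B$ to $\dcl_\cS(B)$ is increasing and agrees with $\tau$ on a dense subset of $N$, so it agrees with $\tau$ everywhere. Thus $B=\dcl_\cS(B)$. For any $a\in N$, the element $\tau(a)$ realizes the image of the order type of $a$ over $B$, so $\tau$ is $\cS$-elementary on $B\cup\{a\}$. Hence $B=N$.

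So $\tau_\chi$ is an $\cS$-automorphism of $N$ for all $\cS\subseteq\cR$ with $k(\cS)\subseteq K$. It is then an automorphism for the structure $\cS^*$ that they generate together. By Lemma \ref{lem:test}, we have $k(\cS^*)\subseteq K$, so $\cS^*$ is the required greatest reduct.

The structure $\Ran^\R$ has asymptotic expansions by \cite[Proposition 4.5]{mil:power}. In this case $\Ran^K\subseteq\cS^*\subseteq\Ran^\R$ and $k(\cS^*)=K$. So $\cS^*=\Ran^K$, by the theorem of Jones and Le Gal recalled in the introduction.
\end{proof}

We turn to the counterexample. Randriambololona \cite{ran} hides the flat function $e^{-1/x}$ behind one of Le Gal's generic smooth functions \cite{leg}. We follow the same plan, but we have to hide a power. We do so behind a generic series whose exponents accumulate before that power is reached.

For $n\ge1$, put $r_n=n/(n+1)$, and choose $c_n\in(0,2^{-n})$ so that the $c_n$ are algebraically independent over $\Q$. For $s\in\R$ and $0<x\le1$, put
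\[
f(x)=\sum_{n\ge1}c_nx^{r_n},\qquad g_s(x)=f(x)+sx^{\sqrt2},
\]
and extend these functions by $0$. The two formulas define analytic functions on $(0,\infty)$. We take for $\cR$ the structure $\R_{\mathrm{an}^*}$ of van den Dries and Speissegger \cite{vdd:spe:gen}, generated by convergent generalized power series. It is o-minimal and polynomially bounded, expands $\Ran^\R$, and defines $f$. By \cite[Theorem B]{vdd:spe:gen}, each of its germs at $0^+$ is a power times a convergent generalized power series. This gives the embedding $H\subseteq\HH$.

\begin{propn}\label{prop:hidden}
For every $s\in\R$, the structure $(\Ran,g_s)$ has field of exponents $\Q$.
\end{propn}

Theorem \ref{question}(1) follows, with $\Rtilde=(\Ran,f)$. Indeed, each $(\Ran,g_s)$ is a reduct of $\Rtilde^\R$. By Zorn's lemma, it is contained in a reduct that is maximal among those with field of exponents $\Q$. Distinct values of $s$ give distinct maximal reducts, since $g_s-g_{s'}$ defines $x^{\sqrt2}$ when $s\ne s'$.

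To prove the proposition, let $\theta=x\frac{d}{dx}$. Let $I$ be the set of pairs $i=(j,m)$, where $j\ge0$ is an integer and $m=at^\gamma$ with real $a,\gamma>0$. We write $j_i,m_i,a_i,\gamma_i$ for these data, and put
\begin{equation}\label{eq:y}
y_i=(\theta^{j_i}f)(m_i)=\sum_nc_nr_n^{j_i}a_i^{r_n}t^{\gamma_ir_n}\in H.
\end{equation}
Let $L=\R(t^\R)$, and let $E_i$ be the real closure in $\HH$ of $L(y_{i'}:i'\ne i)$.

\begin{lemma}\label{lem:generic}
For all $i\in I$ and $b\in E_i$, we have $v(y_i-b)<\gamma_i$.
\end{lemma}

\begin{proof}
Choose a transcendence basis of $\R$ over $\Q$ that contains all the $c_n$, and let $\partial_n$ be the derivation $\partial/\partial c_n$ of $\R$. Applied to coefficients, it gives a derivation of $\HH$, with $v(\partial_nz)\ge v(z)$ for all $z$. Each element of $L$ is killed by $\partial_n$ for all large $n$. If $\partial_n$ kills a positive real number, it kills all its rational powers. So for each $l\in I$ we have $\partial_ny_l=r_n^{j_l}m_l^{r_n}$ for all large $n$.

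The element $b$ is a simple root of a polynomial whose coefficients are polynomials over $L$ in finitely many $y_l$ with $l\ne i$. Applying $\partial_n$ to this relation, we obtain a finite set $J\subseteq I$ containing $i$, and nonzero $B_l\in\HH$ independent of $n$, with $B_i=1$, such that
\begin{equation}\label{eq:der}
\partial_n(y_i-b)=\sum_{l\in J}B_l\,r_n^{j_l}a_l^{r_n}t^{\gamma_lr_n}
\end{equation}
for all large $n$. The term indexed by $l$ has valuation $v(B_l)+\gamma_lr_n$, which is an affine function of $r_n$. As $r_n$ increases to $1$, there is a nonempty $J_0\subseteq J$ such that, for all large $n$, the least valuation is attained exactly for $l\in J_0$. The affine functions for $l\in J_0$ coincide. So these $l$ have the same $\gamma_l$, and the pairs $(j_l,a_l)$ are distinct.

Let $\beta_l\ne0$ be the leading coefficient of $B_l$. The coefficient of the sum \eqref{eq:der} at the least valuation is the value at $r=r_n$ of
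\[
\sum_{l\in J_0}\beta_l\,r^{j_l}a_l^{r}.
\]
This is a nonzero entire function of $r$, so it does not vanish at $r_n$ for large $n$. For such $n$,
\[
v(y_i-b)\le v(\partial_n(y_i-b))=\min_{l\in J}\bigl(v(B_l)+\gamma_lr_n\bigr)\le\gamma_ir_n<\gamma_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hidden}]
Write $g=g_s$. We begin with two remarks on an arbitrary automorphism $\rho$ of the field $\HH$ over $\R$. It is increasing, and hence continuous. Since $v$ is real valued, the powers of an infinitesimal tend to $0$. So, by Taylor's formula, the value of an analytic function at a point infinitely close to a real point of its domain is the limit of its Taylor polynomials. Hence $\rho$ is an $\Ran$-automorphism.

Next, every positive infinitesimal can be written $me^u$, where $m=at^\gamma$ with $a,\gamma>0$, and $u$ is infinitesimal. If $h$ is $f$ or $g$, then each $\theta^jh$ is bounded on $(0,1)$. Taylor's formula with remainder, transferred to $\HH$, gives the convergent expansion
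\[
h(xe^u)=\sum_{j\ge0}(\theta^jh)(x)\frac{u^j}{j!}
\]
for all infinitesimal $x>0$ and $u$. Therefore
\begin{equation}\label{eq:conj}
\begin{gathered}
\text{if }\rho(y_i)=(\theta^{j_i}h)(\rho(m_i))\text{ for all }i\in I,\\
\text{then }\rho\circ f=h\circ\rho\text{ on the positive infinitesimals.}
\end{gathered}
\end{equation}
Since the $r_n$ are rational, \eqref{eq:y} and \eqref{eq:conj} show that every $\tau_\chi$ commutes with $f$ on the positive infinitesimals.

We now conjugate $f$ to $g$. We have $(\theta^{j_i}g)(m_i)=y_i+\delta_i$, where
\[
\delta_i=s(\sqrt2)^{j_i}m_i^{\sqrt2}\in L\qquad\text{and}\qquad v(\delta_i)>\gamma_i.
\]
By Lemma \ref{lem:generic}, the $y_i$ are algebraically independent over $L$. So there is an automorphism $\sigma$ of $L'=L(y_i:i\in I)$ over $L$ with $\sigma(y_i)=y_i+\delta_i$ for all $i$. By the same lemma, $y_i$ and $y_i+\delta_i$ realize the same cut over $E_i$. So the automorphism of $L'$ over $L$ that adds $\delta_i$ to a single $y_i$, and fixes the others, is increasing. On any given element of $L'$, the map $\sigma$ agrees with a finite composition of these. Hence $\sigma$ is increasing, and as it fixes $L$, it preserves $v$. Since $\HH$ is a spherically complete immediate extension of $L'$, Kaplansky's theorem extends $\sigma$ to an automorphism of $\HH$. By \eqref{eq:conj}, we have $\sigma\circ f=g\circ\sigma$ on the positive infinitesimals.

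For any additive $\chi$, the automorphism $\rho=\sigma\tau_\chi\sigma^{-1}$ therefore commutes with $g$ on the positive infinitesimals. It commutes with $g$ elsewhere too, because it is an $\Ran$-automorphism and $g|_{[\varepsilon,1]}$ is definable in $\Ran$ for every real $\varepsilon>0$. So $\rho$ is an $(\Ran,g)$-automorphism of $\HH$. As $\sigma$ fixes $L$, we have $\rho(t^r)=\tau_\chi(t^r)$ for all $r$. Lemma \ref{lem:test} now gives $k(\Ran,g)=\Q$.
\end{proof}

\begin{thebibliography}{vdDM96}

\bibitem[ASP22]{asp} H. Abu Saleh and Y. Peterzil, \emph{Additive reducts of real closed fields and strongly bounded structures}, arXiv:2205.04199.

\bibitem[Ax72]{ax} J. Ax, \emph{Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups}, Amer. J. Math. \textbf{94} (1972), 1195--1204.

\bibitem[Bia97]{bia:sin} R. Bianconi, \emph{Nondefinability results for expansions of the field of real numbers by the exponential function and by the restricted sine function}, J. Symbolic Logic \textbf{62} (1997), 1173--1178.

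\bibitem[Bia05]{bia:power} R. Bianconi, \emph{Undefinability results in o-minimal expansions of the real numbers}, Ann. Pure Appl. Logic \textbf{134} (2005), 43--51.

\bibitem[vdD97]{vdd:Tconvex} L. van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic \textbf{62} (1997), 14--34.

\bibitem[vdD98a]{vdd:dense} L. van den Dries, \emph{Dense pairs of o-minimal structures}, Fund. Math. \textbf{157} (1998), 61--78.

\bibitem[vdD98b]{vdd:tame} L. van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge University Press, 1998.

\bibitem[vdDM94]{vdd:mil:Ranexp} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994), 19--56.

\bibitem[vdDM96]{vdd:mil:geocat} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

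\bibitem[vdDS98]{vdd:spe:gen} L. van den Dries and P. Speissegger, \emph{The real field with convergent generalized power series}, Trans. Amer. Math. Soc. \textbf{350} (1998), 4377--4421.

\bibitem[vdDS00]{vdd:spe:multi} L. van den Dries and P. Speissegger, \emph{The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. (3) \textbf{81} (2000), 513--565.

\bibitem[Gab96]{gab} A. Gabrielov, \emph{Complements of subanalytic sets and existential formulas for analytic functions}, Invent. Math. \textbf{125} (1996), 1--12.

\bibitem[JKS16]{jks} G. Jones, J. Kirby and T. Servi, \emph{Local interdefinability of Weierstrass elliptic functions}, J. Inst. Math. Jussieu \textbf{15} (2016), 673--691.

\bibitem[JLG20]{jl} G. Jones and O. Le Gal, \emph{Powers are easy to avoid}, arXiv:2011.10335.

\bibitem[Kap22]{kaplan} E. Kaplan, \emph{$T$-convex $T$-differential fields and their immediate extensions}, Pacific J. Math. \textbf{320} (2022), 261--298.

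\bibitem[Kap42]{kaplansky} I. Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. \textbf{9} (1942), 303--321.

\bibitem[KK03]{kuh} F.-V. Kuhlmann and S. Kuhlmann, \emph{Valuation theory of exponential Hardy fields I}, Math. Z. \textbf{243} (2003), 671--688.

\bibitem[LG10]{leg} O. Le Gal, \emph{A generic condition implying o-minimality for restricted $C^\infty$-functions}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{19} (2010), 479--492.

\bibitem[MPP92]{mpp} D. Marker, Y. Peterzil and A. Pillay, \emph{Additive reducts of real closed fields}, J. Symbolic Logic \textbf{57} (1992), 109--117.

\bibitem[Mil94a]{mil:power} C. Miller, \emph{Expansions of the real field with power functions}, Ann. Pure Appl. Logic \textbf{68} (1994), 79--94.

\bibitem[Mil94b]{mil:exp} C. Miller, \emph{Exponentiation is hard to avoid}, Proc. Amer. Math. Soc. \textbf{122} (1994), 257--259.

\bibitem[Mil]{mil:upgrade} C. Miller, \emph{An upgrade for ``Expansions of the real field with power functions''}, note available at \texttt{people.math.osu.edu/miller.1987/newpowers.pdf}.

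\bibitem[Pet93]{pet} Y. Peterzil, \emph{Reducts of some structures over the reals}, J. Symbolic Logic \textbf{58} (1993), 955--966.

\bibitem[Ran13]{ran} S. Randriambololona, \emph{Two remarks on polynomially bounded reducts of the restricted analytic field with exponentiation}, arXiv:1303.4407.

\bibitem[Sou02]{sou} R. Soufflet, \emph{Asymptotic expansions of logarithmic-exponential functions}, Bull. Braz. Math. Soc. \textbf{33} (2002), 125--146.

\bibitem[Wil96]{wil} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\end{thebibliography}

\end{document}
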